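\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\bx}{\mathbf x}
\newcommand{\bw}{\mathbf w}
\newcommand{\bp}{\mathbf p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
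\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title[The wave equation on two-step groups]
{Endpoint bounds and counterexamples for the wave equation on two-step groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sub-Laplacian on a two-step stratified group of topological
dimension $d$. We prove $L^p$ bounds for the wave equation with the endpoint
loss of $(d-1)|1/p-1/2|$ derivatives, and the corresponding bound on the standard
Hardy space, under a condition which holds on all M\'etivier groups and on many
degenerate groups. We show that these bounds fail on general two-step groups, and
that so does the Mikhlin--H\"ormander theorem with threshold $d/2$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $L$ be a homogeneous sub-Laplacian on a stratified group $G$ of topological
dimension $d$, and let $u$ solve
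\[
(\partial_\tau^2+L)u=0,\qquad u|_{\tau=0}=f,\qquad \partial_\tau u|_{\tau=0}=g .
\]
We ask for which $\gamma$ one has
\begin{equation}\label{Sob}
\|u(\cdot,\tau)\|_p\lc \|(I+\tau^2L)^{\frac\gamma2}f\|_p
+\|\tau(I+\tau^2L)^{\frac{\gamma-1}2}g\|_p .
\end{equation}
On $\R^d$, for $1<p<\infty$, the answer of Miyachi \cite{Mi} and Peral \cite{Pe} is
\[
\gamma\ge\gamma(p):=(d-1)\Big|\frac1p-\frac12\Big| .
\]
Seeger, Sogge and Stein \cite{SSS} obtained the same exponent for elliptic
operators on compact manifolds. Martini, M\"uller and Nicolussi Golo \cite{MMN}
showed that no sub-Laplacian admits a smaller one.

Matching upper bounds are known in few nonelliptic cases. M\"uller and Stein
\cite{MSt2} treated the Heisenberg groups for $\gamma>\gamma(p)$. M\"uller and
Seeger \cite{MS} reached the endpoint for the distinguished sub-Laplacian on a
group of Heisenberg type. Martini and M\"uller \cite{MM4} proved \eqref{Sob} for
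$\gamma>\gamma(p)$ on all M\'etivier groups and posed the endpoint as an open
problem (see also \cite{MNSS}). They also suggested that $\gamma(p)$ should be the
critical exponent at least whenever the Mikhlin--H\"ormander theorem for $L$ holds
with the Euclidean threshold $d/2$. Whether that theorem holds on every stratified
group is a well-known question, which has been open even in step two
\cite{MM3,HY}.

We solve the endpoint problem and answer the other two questions in the negative.
Let $N_{d_1,2}$ denote the free two-step group with $d_1$ generators.

\begin{theorem*}
Let $1<p<\infty$.

(i) For every homogeneous sub-Laplacian on a M\'etivier group, \eqref{Sob} holds
for all $\gamma\ge\gamma(p)$.

(ii) On $N_{3,2}$, \eqref{Sob} fails for all $\gamma<d\,|1/p-1/2|$.

(iii) On $N_{4,2}$, where $d=10$, the Mikhlin--H\"ormander threshold equals $6$.
\end{theorem*}

As in \cite{MS}, we subordinate the wave operator to the Schr\"odinger group and
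decompose in the central frequency. We remove the poles of Mehler's formula by
writing it as a superposition of Gaussians. This is a version of the complex phase
method of Laptev, Safarov and Vassiliev \cite{LSV}, which was brought to two-step
groups in \cite{MM4}. The new ingredient is a Riemannian metric on the dual of the
second layer, which determines the shape of the second dyadic decomposition of
\cite{SSS} uniformly through all degeneracies of the bracket. This metric is
dominated by the Hessian of a convex function whose gradient grows logarithmically,
so its volume is easy to control. The counterexamples come from waves which are in
the ground state in the nondegenerate directions of the bracket and travel along
its radical.

Part (i) holds for a much larger class of groups, and (ii) and (iii) belong to a
family of examples. We now state these results.

\section{The results for two-step groups}

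\subsection{\it Two-step groups}
Let $G=\R^{d_1}\times\R^{d_2}$, $d_2\ge1$, with the product
\[
(x,u)\cdot(x',u')=(x+x',u+u'+\tfrac12[x,x']),\qquad
\mu\cdot[x,x']=\inn{J_\mu x}{x'} ,
\]
where $\mu\mapsto J_\mu$ is an injective linear map from $\R^{d_2}$ to the real
skew-symmetric $d_1\times d_1$ matrices. Let $X_j$ be the left-invariant vector
field which equals $\partial_{x_j}$ at the origin, and let $L=-\sum X_j^2$. Every
homogeneous sub-Laplacian on a two-step stratified group has this form. Put
$d=d_1+d_2$ and $Q=d_1+2d_2$, and define
\[
\kappa=\kappa(G)=\inf\Big\{\beta\in\R:\
\int_{\R^{d_2}}\frac{(1+|\mu|)^{-\beta}}{\det(I+J_\mu)}\,d\mu<\infty\Big\}.
\]
If $\omega_\mu=\mu\cdot[\,\cdot,\cdot\,]$, then
$\det(I+J_\mu)=\sum_l|\omega_\mu^{\wedge l}/l!|^2$. Hence $\kappa$ does not depend
on the choice of $L$, and
\begin{equation}\label{rank}
\kappa\le d_2-\min_{\mu\ne0}\rank J_\mu .
\end{equation}

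The group is a {\it M\'etivier group} if $J_\mu$ is invertible for all $\mu\ne0$.
Then $\mu\mapsto J_\mu x\in x^\perp$ is injective for $x\neq 0$, so $d_2<d_1$ and
$\kappa<0$. By \eqref{rank} we also have $\kappa<0$ whenever $d_2=1$, and more
generally whenever all nonzero $J_\mu$ have rank greater than $d_2$. The condition
$\kappa<0$ is preserved by direct products and by adding Euclidean factors.

\subsection{\it The main results}
We write $a\in S^{-\gamma}$ if $|a^{(j)}(s)|\le C_j(1+|s|)^{-\gamma-j}$ for all $j$.

\begin{theorem}\label{Lp}
Let $\kappa<0$, $1<p<\infty$ and $a\in S^{-\gamma(p)}$. Then
$a(\tau\sqrt L)e^{i\tau\sqrt L}$ is bounded on $L^p(G)$, uniformly in $\tau\in\R$,
and \eqref{Sob} holds for $\gamma\ge\gamma(p)$.
\end{theorem}

For $p=1$, \cite{MS} uses a local isotropic Hardy space, which is not dilation
invariant, and leaves open whether there is a Hardy space bound which is uniform
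in $\tau$. The standard space $H^1(G)$ of Folland and Stein \cite{FS} provides one.

\begin{theorem}\label{H1}
Let $\kappa<0$ and $a\in S^{-(d-1)/2}$. Then $a(\tau\sqrt L)e^{i\tau\sqrt L}$ is
bounded on $H^1(G)$, uniformly in $\tau\in\R$.
\end{theorem}

The underlying $L^1$ estimate applies to every two-step group.

\begin{theorem}\label{L1}
Let $\chi\in C^\infty$ be supported in $[1/2,2]$. For $\la\ge1$ and $\eps>0$,
\[
\|\chi(\sqrt L/\la)e^{\pm i\sqrt L}\|_{1\to1}\lc
\begin{cases}\la^{\frac{d-1}2}&\text{if }\kappa<0,\\
C_\eps\la^{\frac{d-1+\kappa}2+\eps}&\text{if }\kappa\ge0.\end{cases}
\]
\end{theorem}

For the counterexamples, let $r\ge2$ be even, let $k\ge1$, and let $J_\circ$ be the
standard symplectic $r\times r$ matrix. Let $G_{r,k}$ be the group given by
\[
J_\mu=\begin{pmatrix}\tau J_\circ&A\\-A^\intercal&C\end{pmatrix},\qquad
\mu=(\tau,A,C)\in\R\times\R^{r\times k}\times\mathfrak{so}(k).
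\]
Thus $d_1=r+k$ and $d_2=1+rk+\binom k2$. Note that $G_{2,k}=N_{k+2,2}$.

\begin{theorem}\label{lower}
Let $G=G_{r,k}$. There is $\chi\in C^\infty$, supported in $[1/2,2]$, such that for
$1\le p\le2$ and large $\la$
\[
\|\chi(\sqrt L/\la)e^{\pm i\sqrt L}\|_{p\to p}\gc
\la^{(d+r(k-1))(\frac1p-\frac12)-\binom k2(1-\frac1p)} .
\]
\end{theorem}

Consequently the term $\kappa$ in Theorem \ref{L1} cannot be reduced in general. On
$N_{3,2}$ we have $\det(I+J_\mu)=1+|\mu|^2$, so $\kappa=1$. On $N_{4,2}$ we have
$\det(I+J_\mu)=1+|\mu|^2+\operatorname{Pf}(J_\mu)^2$, and the Pfaffian is a
nondegenerate indefinite quadratic form on $\R^6$, so $\kappa=3$. For $p=1$,
Theorems \ref{L1} and \ref{lower} therefore give the same exponent, namely $3$ on
$N_{3,2}$ and $6$ on $N_{4,2}$.

\subsection{\it Spectral multipliers}
Fix a nonzero $\eta\in C_c^\infty(0,\infty)$. Let $\varsigma(L)$ be the infimum of
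all $\alpha$ such that
\[
\|m(L)\|_{p\to p}\le C_p\sup_{t>0}\|\eta\, m(t\,\cdot)\|_{L^2_\alpha},
\qquad 1<p<\infty .
\]
Christ \cite{Ch} and Mauceri and Meda \cite{MaMe} proved $\varsigma(L)\le Q/2$.
M\"uller and Stein \cite{MSt1} and Hebisch \cite{He} found that $\varsigma(L)=d/2$
on Heisenberg and related groups. The same is known for $N_{3,2}$ \cite{MM1}, for
two-step groups with $d\le7$ or $d_2\le2$ \cite{MM2}, for suitable sub-Laplacians
on Heisenberg--Reiter groups \cite{Ma2}, and for the Engel group \cite{HY}. On
every two-step group, $d/2\le\varsigma(L)<Q/2$ \cite{MM3}.

\begin{theorem}\label{mult}
(i) On every two-step group, $\varsigma(L)\le\frac12(d+\max\{\kappa,0\})$. In
particular $\varsigma(L)=d/2$ if $\kappa\le0$.

(ii) On $G_{r,k}$, $\varsigma(L)\ge\frac12(d+r(k-1))$.

(iii) On $N_{d_1,2}$ with $3\le d_1\le7$, $\varsigma(L)=\frac d2+d_1-3$.
\end{theorem}

\begin{remarks*}
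(i) For $r=k^2$ and $k\to\infty$ we have $Q/d\to2$, and (ii) gives
$\varsigma(L)\ge Q/2-O(Q^{2/3})$. Hence no bound $\varsigma(L)\le cd$ with $c<1$
holds for all two-step groups.

(ii) We do not claim that $\kappa<0$ is necessary in Theorem \ref{Lp}, and we do
not determine the exact exponents for all groups with $\kappa>0$. The case $d_1=3$
of (iii) is the theorem of \cite{MM1}.
\end{remarks*}

\section{Some notation}
We write $A\lc B$ for $A\le CB$, and $A\approx B$ if also $B\lc A$. Constants may
depend on $G$. The product $\inn{\cdot}{\cdot}$ is extended {\it bilinearly} to
complex vectors. Points of $G$ are $\bx=(x,u)$. We put $U=-i\nabla_u$ and
$f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}du$.

The kernel $K$ of a left-invariant operator $T$ is defined by
\[
Tf(\bx)=f*K(\bx)=\int f(\mathbf y)K(\mathbf y^{-1}\bx)\,d\mathbf y .
\]
By Hulanicki's theorem \cite{Hu}, the map from $m$ to the kernel of $m(L)$ is
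continuous from $\cS(\R)$ to $\cS(G)$.

Let $\cB_\rho=\{|x|\le\rho,\ |u|\le\rho^2\}$. An {\it atom} is a left translate of
a function $f$ supported in some $\cB_\rho$ with $|f|\le\rho^{-Q}$ and $\int f=0$.
The space $H^1(G)$ consists of the sums of atoms with $\ell^1$ coefficients. Using
the dilations $(x,u)\mapsto(tx,t^2u)$ and complex conjugation, we may restrict
attention to $e^{-i\sqrt L}$.

\section{The Schr\"odinger group as a superposition of Gaussians}

\subsection{\it Mehler's formula}\label{Mehlersec}
For a real skew-symmetric matrix $J$ let
$L_J=-\sum_j(\partial_{x_j}+\frac i2(Jx)_j)^2$. Then $(Lf)^\mu=L_{J_\mu}f^\mu$, and
the kernel $K$ of $m(L)$ satisfies $K^\mu=m(L_{J_\mu})\delta$. The Hermitian matrix
$B=\frac i2J$ has eigenvalues $\pm\beta_j$, where $\beta_j\ge 0$ and
$1\le j\le\lfloor d_1/2\rfloor$, and a further eigenvalue $0$ if $d_1$ is odd.

We use the following standard facts (see \cite{Ga} and \cite[\S3]{MS}). In suitable
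orthonormal coordinates, $L_J$ is a sum of operators acting in separate planes, one
for each $\beta_j$, plus $-\partial^2$ in the last variable if $d_1$ is odd. If
$\beta_j>0$, the planar operator has the eigenvalues $2\beta_j(2l+1)$, $l\ge0$, and
the projection of $\delta$ to its lowest eigenspace is
$\pi^{-1}\beta_je^{-\beta_j|x|^2/2}$. The heat kernel $e^{-tL_J}\delta$ is dominated
by the Euclidean one. Finally, if $\sigma>0$ and no $\beta_j$ is a positive multiple
of $\pi$, then
\begin{equation}\label{Mehler}
e^{-\frac i{2\sigma}L_{\sigma J}}\delta(x)=\Big(\frac\sigma{2\pi i}\Big)^{d_1/2}
\prod_j\frac{\beta_j}{\sin\beta_j}\;e^{\frac{i\sigma}2\inn{(B\cot B)x}x}.
\end{equation}

\subsection{\it Removing the poles}
Let $w(b)=(1+b^2)^{1/2}$ and $B_\mu=\frac i2J_\mu$. The matrices
\[
P_\mu=\cos B_\mu,\qquad S_\mu=\frac{\sin B_\mu}{B_\mu},\qquad W_\mu=w(B_\mu)
\]
are real and symmetric, and they commute. We often omit the index $\mu$. Define
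\[
\phi(x,\xi,\mu)=\inn x{P\xi}-\tfrac12\inn{S\xi}{P\xi}
+\tfrac i2\inn{W(x-S\xi)}{x-S\xi}.
\]

\begin{lemma}\label{gauss}
There is a continuous function $D$ on $\R^{d_2}$ with $D^2=\det(P-iWS)$ such that,
whenever $S_\mu$ is invertible,
\[
e^{-\frac i{2\sigma}L_{\sigma J_\mu}}\delta(x)
=\Big(\frac\sigma{2\pi}\Big)^{d_1}D(\mu)\int e^{i\sigma\phi(x,\xi,\mu)}d\xi .
\]
\end{lemma}

\begin{proof}
With $F=PS^{-1}=B\cot B$ and $z=S\xi-x$ we have
$\phi=\frac12\inn{Fx}x+\frac i2\inn{(W+iF)z}z$. Diagonalize $W$ and $F$, evaluate
the Gaussian integral in $z$, and compare with \eqref{Mehler}. This gives the
formula with
\[
D=c\prod_j\Big(\cos\beta_j-iw(\beta_j)\frac{\sin\beta_j}{\beta_j}\Big),
\]
where $c=1$ for even $d_1$ and $c=(1-i)^{1/2}$ for odd $d_1$.
\end{proof}

\section{Basic decompositions and a refined estimate}

The following is the subordination formula of \cite[\S4]{MS} in our normalization.

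\begin{lemma}\label{sub}
Let $\chi\in C^\infty$ be supported in $[1/2,2]$. For $\la\ge1$ and $y\ge0$,
\[
\chi(\sqrt y)e^{-i\la\sqrt y}
=\la^{1/2}\int a_\la(s)e^{-\frac{i\la}2(s+y/s)}ds+e_\la(y).
\]
Here the $a_\la$ are supported in $[1/4,4]$ and bounded in $C^\infty$,
\[
a_\la(s)=e^{i\pi/4}(2\pi s)^{-1/2}\chi(s)+O(\la^{-1}),
\]
and $\la^Ne_\la$ is bounded in $\cS(\R)$ for each $N$.
\end{lemma}

\begin{proof}
By Fourier inversion the left side equals
$\frac\la{2\pi}\int M(\omega)e^{-i\la\omega y}d\omega$, where
$M(\omega)=\int2t\chi(t)e^{i\la(\omega t^2-t)}dt$. For $\omega\notin[1/6,3/2]$,
integration by parts shows that $M$ and its derivatives are
$O(\la^{-N}(1+|\omega|)^{-N})$. With a smooth cutoff, this range gives $e_\la$. For
$\omega\in[1/8,2]$ put $\omega=1/(2s)$. The phase becomes $(t-s)^2/(2s)-s/2$, and
stationary phase gives the assertions on $a_\la$.
\end{proof}

Here and below, upper bounds are uniform for $\chi$ in a bounded set of $C^\infty$.
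Let $1=\sum_{n\ge0}\psi_n$ be a standard dyadic partition of unity on $\R^{d_2}$,
with $1+|\mu|\approx2^n$ and $|\mu|\le2^{n+1}$ on $\supp\psi_n$. Set
\[
T_{\la,n}=\la^{1/2}\int a_\la(s)\,e^{-\frac{i\la s}2}\,e^{-\frac{iL}{2\la s}}\,
\psi_n\Big(\frac U{\la s}\Big)ds ,
\]
and let $K_{\la,n}$ be its kernel. Since $L_{J_\mu}\ge\|J_\mu\|\gc|\mu|$, there is
$\zeta\in C_c^\infty(\R^{d_2})$ with
$\chi(\sqrt L/\la)=\zeta(U/\la^2)\chi(\sqrt L/\la)$. Hence, for a large constant
$C_0$,
\begin{equation}\label{dec}
\chi(\sqrt L/\la)e^{-i\sqrt L}
=\zeta(U/\la^2)\Big[\sum_{2^n\le C_0\la}T_{\la,n}+e_\la(L/\la^2)\Big].
\end{equation}
On $L^1$, the operators $\zeta(U/\la^2)$ are uniformly bounded and
$e_\la(L/\la^2)$ has norm $O(\la^{-N})$. Moreover
\begin{equation}\label{L2}
\|T_{\la,n}\|_{2\to2}\lc1 .
\end{equation}
Indeed, $a_\la(s)\psi_n(\mu/\la s)$ has uniformly bounded variation in $s$. Apply van
der Corput's lemma to the phase $s+y/s$, using its first derivative if
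$0\le y\le1/100$ and its second derivative otherwise.

\begin{prop}\label{main}
Let $\beta>\kappa$ and $2^n\le C_0\la$. Then
\begin{equation}\label{main1}
\|K_{\la,n}\|_1\lc2^{n\beta/2}\la^{\frac{d-1}2}.
\end{equation}
For $0<\rho\le1$ there is a compact set $\cN=\cN_{n,\rho}\subset G$ such that
\begin{gather}
|\cB_\rho\cdot\cN|\lc2^{n(d_2+2)}\rho,\label{main2}\\
\|K_{\la,n}\|_{L^1(G\setminus\cN)}\lc2^{n(1+\beta/2)}(\la\rho)^{-1}\la^{\frac{d-1}2}.
\label{main3}
\end{gather}
\end{prop}

Theorem \ref{L1} follows from \eqref{dec} and \eqref{main1} by summing in $n$. We
prove the proposition in the next two sections.

\section{A metric on the dual of the second layer}

Fix $\mu\in\R^{d_2}$ and an orthonormal eigenbasis of $B_\mu$, with eigenvalues
$b_1,\dots,b_{d_1}$, and let $w_i=w(b_i)$. For $\nu\in\C^{d_2}$ let $(N_{ij})$ be the
matrix of $B_\nu$ in this basis, and define
\[
H_\mu(\nu)=\sum_{i,j}\frac{|N_{ij}|^2}{w_i+w_j}.
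\]
Equivalently, $H_\mu(\nu)$ is the value at $B_\nu$ of the Hilbert--Schmidt form of
the inverse of the positive operator $X\mapsto W_\mu X+XW_\mu$. In particular it
decreases when $W_\mu$ increases. We have
$H_\mu(\nu)=H_\mu(\Re\nu)+H_\mu(\Im\nu)$, and we identify $H_\mu$ with a positive
real $d_2\times d_2$ matrix. Clearly
\begin{equation}\label{Hsize}
\frac{|\nu|^2}{1+|\mu|}\lc H_\mu(\nu)\lc|\nu|^2,\qquad
H_\mu(\mu)\approx\frac{|\mu|^2}{1+|\mu|}.
\end{equation}
For $X=P,S,W$ write $\delta_1X=X_{\mu+\nu}-X_\mu$ and
$\delta_2X=\delta_1X-\partial_\nu X_\mu$.

\begin{lemma}\label{pert}
There is $c_0>0$, independent of $\mu$, such that $P,S,W$ and $D$ extend
holomorphically to $\{\mu+\nu:|\nu|<c_0\}$. On this ball $|D|\lc1$ and
\begin{align}
\|\delta_1W\|+\|W_\mu\,\delta_1S\|+\|\delta_1P\|&\lc|\nu|,\label{p0}\\
\|W_\mu^{1/2}\delta_1S\|+\|W_\mu^{-1/2}\delta_1P\|&\lc H_\mu(\nu)^{1/2},\label{p1}\\
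\|\delta_2S\|+\|W_\mu^{-1}\delta_2P\|&\lc H_\mu(\nu).\label{p2}
\end{align}
\end{lemma}

\begin{proof}
Let $f$ be holomorphic in the strip $|\Im b|<1$. Expanding the resolvent in Cauchy's
formula gives, for small $|\nu|$, the Daleckii--Krein series
\begin{equation}\label{DK}
f(B_{\mu+\nu})_{ij}=\sum_{l\ge0}\ \sum_{i=i_0,i_1,\dots,i_l=j}
f[b_{i_0},\dots,b_{i_l}]\,N_{i_0i_1}\cdots N_{i_{l-1}i_l}.
\end{equation}
The divided differences satisfy $|f[t_0,\dots,t_l]|\le\sup_\R|f^{(l)}|/l!$. For
$f=w$ and $l\ge1$ this is $O(2^l)$, because $w'$ is bounded on $|\Im b|\le1/2$.

Let $f_0(b)=b^{-1}\sin b$, $l\ge1$ and $M=\max_jw(t_j)$. We claim that
\begin{equation}\label{dd}
|f_0[t_0,\dots,t_l]|\le 3/M,\qquad|\cos[t_0,\dots,t_l]|\le3w(t_0)/M .
\end{equation}
All derivatives of $f_0$, $\sin$ and $\cos$ are bounded by $1$. The identity
\[
t_0f_0[t_0,\dots,t_l]=\sin[t_0,\dots,t_l]-f_0[t_1,\dots,t_l]
\]
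and the symmetry in the nodes give $M|f_0[t_0,\dots,t_l]|\le(l+2)/l!$. Next,
$(t_j-t_0)\cos[t_0,\dots,t_l]$ is a difference of two divided differences of order
$l-1$, and $w(t_j)\le w(t_0)+|t_j-t_0|$. Hence
$M|\cos[t_0,\dots,t_l]|\le(w(t_0)+2l)/l!$. This proves \eqref{dd}.

In a term of \eqref{DK}, put $M=\max_jw_{i_j}$. Each factor $N_{i_{j-1}i_j}$ is
$O(|\nu|)$, and its modulus is also at most $(2MH_\mu(\nu))^{1/2}$. Use the second
bound for no factor, one factor or two factors, and the first bound for the others.
With \eqref{dd} and $w_{i_0}\le M$, summation of a geometric series gives
\eqref{p0}, \eqref{p1} and \eqref{p2}, respectively.

At $\mu$ the matrix $P-iWS$ is normal, and its eigenvalues have moduli
$(1+f_0(b_i)^2)^{1/2}\in[1,\sqrt2]$. By \eqref{p0} it changes by $O(|\nu|)$. So for
small $c_0$ its determinant has modulus $\approx1$ on the ball, and has a
holomorphic square root there. The root which equals $D$ at $\mu$ agrees with $D$
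at all real points, by continuity.
\end{proof}

By Cauchy's estimates, all derivatives of $P$ and $S$ are bounded on $\R^{d_2}$.
We decrease $c_0$ so that $\|\delta_1W\|\le1/2$. Since $W\ge I$, we then have
\begin{equation}\label{slow}
W_{\mu'}\approx W_\mu\quad\text{and}\quad H_{\mu'}\approx H_\mu
\qquad\text{if }|\mu-\mu'|<c_0,
\end{equation}
in the sense of quadratic forms.

\begin{lemma}\label{vol}
Let $\Omega_n$ be the unit neighborhood of $\supp\psi_n$. For $\beta>\kappa$,
\[
\int_{\Omega_n}\Big(\frac{\det H_\mu}{\det W_\mu}\Big)^{1/2}d\mu\lc2^{n\beta/2}.
\]
\end{lemma}

\begin{proof}
Let $V(\mu)=\tr f(B_\mu)$, where $f'=\operatorname{arsinh}$, so that $f''=1/w$. Then
$\partial_\nu V=\tr(f'(B_\mu)B_\nu)$, and thus $|\nabla V|\lc1+n$ on $\Omega_n$. By
\eqref{DK}, for real $\nu$,
\[
\partial_\nu^2V=\sum_{i,j}f'[b_i,b_j]\,|N_{ij}|^2\ge H_\mu(\nu),
\]
because $f'[b_i,b_j]$ is the mean of $1/w$ between $b_i$ and $b_j$. Hence $V$ is
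strictly convex, $\nabla V$ is injective, and
\[
\int_{\Omega_n}\det H_\mu\,d\mu\le\int_{\Omega_n}\det V''\,d\mu
=|\nabla V(\Omega_n)|\lc(1+n)^{d_2}.
\]
Since $\det W_\mu\approx\det(I+J_\mu)$, we also have
$\int_{\Omega_n}(\det W_\mu)^{-1}d\mu\lc2^{n\beta'}$ for $\kappa<\beta'<\beta$.
Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{$L^1$ estimates}\label{L1sec}

In this section $T=2^n\le C_0\la$.

\subsection{\it The phase function}
For $\theta=(\xi,\mu)$ let
\[
\Phi(\bx,\theta)=\phi(x,\xi,\mu)+\mu\cdot u-\tfrac12,\qquad\Psi=\Re\Phi .
\]
Lemma \ref{gauss} applies for almost every $\mu$. With Fourier inversion in $u$ it
gives $K_{\la,n}=\int K_\xi\,d\xi$, where
\begin{equation}\label{Kxi}
K_\xi(\bx)=\frac{\la^{d+1/2}}{(2\pi)^d}\iint s^da_\la(s)\psi_n(\mu)D(\mu)
e^{i\la s\Phi(\bx,\xi,\mu)}d\mu\,ds .
\end{equation}
The interchange of integrals is valid in $\cS'(G)$. Indeed, the integral of
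$e^{i\la s\phi}$ against a Schwartz function of $x$ decays rapidly in
$|S\xi|+|P\xi|$, and $|BS\xi|^2+|P\xi|^2=|\xi|^2$. It therefore suffices to estimate
$\int\|K_\xi\|_1d\xi$.

Define $\bx(\theta)=(S\xi,u(\theta))$ by
\begin{equation}\label{utheta}
\nu\cdot u(\theta)=\tfrac12\inn{(\partial_\nu S)\xi}{P\xi}
-\tfrac12\inn{S\xi}{(\partial_\nu P)\xi},\qquad\nu\in\R^{d_2}.
\end{equation}
Then
\begin{gather}
\nabla_\theta\Psi(\bx,\theta)=0\quad\text{at }\bx=\bx(\theta),\label{crit}\\
\Psi(\bx,\theta)=\tfrac12(|\xi|^2-1)+\inn{\bx-\bx(\theta)}{(P\xi,\mu)} .\label{aff}
\end{gather}
The first identity follows by differentiation. For the second, take $\nu=\mu$ in
\eqref{utheta}. Then $\partial_\nu S=P-S$ and $\partial_\nu P=-B^2S$, so that
$2\mu\cdot u(\theta)=|\xi|^2-\inn{S\xi}{P\xi}$.

\subsection{\it Wave packets}
Fix $\xi$ and put
\[
A_\mu=\eps_0\,\la^{-1/2}(1+|\xi|)^{-1}H_\mu^{-1/2}.
\]
By \eqref{Hsize} and $T\le C_0\la$, we can fix $\eps_0>0$ so that
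$\|A_\mu\|<c_0/4$ on $\Omega_n$. We split $\psi_n$ first by a lattice partition of
unity of small fixed mesh. On each piece $H_\mu$ is comparable to a constant form,
by \eqref{slow}, and we split again by a lattice partition adapted to $A_\mu$. This
gives $\psi_n=\sum_\iota\psi^\iota$ and points $\mu_\iota\in\supp\psi_n$ such that
the functions $\omega\mapsto\psi^\iota(\mu_\iota+A_{\mu_\iota}\omega)$ are supported
in the unit ball and bounded in $C^\infty$, and such that the corresponding
ellipsoids have bounded overlap. By \eqref{slow} and Lemma \ref{vol},
\begin{equation}\label{count}
\sum_\iota(\det W_{\mu_\iota})^{-1/2}\lc\la^{d_2/2}(1+|\xi|)^{d_2}\,T^{\beta/2}.
\end{equation}

Let $K_{\xi,\iota}$ be given by \eqref{Kxi} with $\psi^\iota$ in place of $\psi_n$.
Fix $\iota$, and write $\mu=\mu_\iota$, $\theta=(\xi,\mu)$ and $A=A_\mu$. We
introduce the coordinates $Z=(y,v)\in\R^d$, where
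\[
y=\la^{1/2}W_\mu^{1/2}(x-S_\mu\xi),\qquad v=\la A(u-u(\theta)),
\]
and the weight $\cR=1+|Z|+\la|\Psi(\bx,\theta)|$.

\begin{lemma}\label{packet}
For every $N$, $|K_{\xi,\iota}|\le C_N\la^{d+1/2}\det A\;\cR^{-N}$.
\end{lemma}

\begin{proof}
Let $\nu=A\omega$ with $\omega\in\C^{d_2}$, $|\omega|\le2$, and let
$z=x-S_\mu\xi$. By bilinearity and \eqref{utheta},
\[
\Phi(\bx,\xi,\mu+\nu)=\Psi(\bx,\theta)+\nu\cdot(u-u(\theta))+R_1+R_2,
\]
where
\begin{align*}
R_1&=\inn z{\delta_1P\,\xi}+\tfrac12\inn{S_\mu\xi}{\delta_2P\,\xi}
-\tfrac12\inn{\delta_2S\,\xi}{P_\mu\xi}-\tfrac12\inn{\delta_1S\,\xi}{\delta_1P\,\xi},\\
R_2&=\tfrac i2\inn{W_{\mu+\nu}(z-\delta_1S\,\xi)}{z-\delta_1S\,\xi}.
\end{align*}
We have $\la|\xi|^2H_\mu(\nu)\lc1$ and $\|W_\mu S_\mu\|\le\sqrt2$. Thus \eqref{p1}
and \eqref{p2} give $\la|R_1|\lc1+|y|$. Also $\la R_2=\frac i2\inn{M(y-y')}{y-y'}$,
where $M=W_\mu^{-1/2}W_{\mu+\nu}W_\mu^{-1/2}$ satisfies $\|M-I\|\le1/2$, and
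$y'=\la^{1/2}W_\mu^{1/2}\delta_1S\,\xi$ is bounded. So $R=R_1+R_2$ satisfies
\[
\la|R|\lc1+|y|^2,\qquad\la\Im R\ge|y|^2/8-C .
\]
By Cauchy's estimates in $\omega$, all derivatives of $D(\mu+A\omega)e^{i\la sR}$ in
$(s,\omega)$ are $O(e^{-c|y|^2})$ for $s\in[1/4,4]$ and $|\omega|\le1$. Therefore
\[
K_{\xi,\iota}=\la^{d+1/2}\det A\iint
e^{is(\la\Psi(\bx,\theta)+\omega\cdot v)}\,\Gamma(s,\omega)\,d\omega\,ds ,
\]
where $\Gamma$ is supported in that set and has derivatives $O(e^{-c|y|^2})$.
Integrate by parts in the variables $(s,s\omega)$.
\end{proof}

\subsection{\it Proof of \eqref{main1}}
By \eqref{aff},
\begin{equation}\label{ell}
\la\Psi(\bx,\theta)=\tfrac\la2(|\xi|^2-1)+\ell\cdot Z,\qquad
\ell=(\la^{1/2}W_\mu^{-1/2}P_\mu\xi,\ A^{-1}\mu).
\end{equation}
From \eqref{Hsize} we get $|\ell|\lc(1+|\xi|)(\la T)^{1/2}$. Dividing \eqref{ell} by
this quantity, we see that
\begin{equation}\label{energy}
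1+|\xi|\lc E_\xi:=1+(\la/T)^{1/2}\big||\xi|-1\big|\lc\cR .
\end{equation}
If $\|B_\mu\|\ge1$, then $|\ell|\gc(\la T)^{1/2}$ by \eqref{Hsize}. Otherwise
$T\approx1$ and $P_\mu\approx W_\mu\approx I$. In that case $|\ell|\gc\la^{1/2}$ for
$|\xi|\ge1/2$, and $E_\xi\gc\la^{1/2}$ for $|\xi|\le1/2$. Since
$\int\cR^{-d-2}dZ\lc(1+|\ell|)^{-1}$, we obtain in all cases
\[
\int\cR^{-N-d-3}dZ\lc(\la T)^{-1/2}E_\xi^{-N}.
\]
Now $d\bx=\la^{-d_1/2-d_2}(\det W_\mu)^{-1/2}(\det A)^{-1}dZ$. Lemma \ref{packet},
\eqref{count} and \eqref{energy} therefore give, for every $N$,
\begin{equation}\label{weighted}
\sum_\iota\|\cR^2K_{\xi,\iota}\|_1\lc\la^{\frac{d+1}2}(\la T)^{-1/2}\,T^{\beta/2}E_\xi^{-N}.
\end{equation}
As $\int E_\xi^{-N}d\xi\lc(T/\la)^{1/2}$ for large $N$, \eqref{main1} follows.

\subsection{\it The exceptional set}
Following \cite{SSS}, we use a union of plates. Let
$\Theta_n=\{(\xi,\mu):1/2\le|\xi|\le2,\ |\mu|\le2T\}$ and
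\[
\cN=\bigcup_{\theta\in\Theta_n}
\big\{\bx:\ |\bx-\bx(\theta)|^2+|\Psi(\bx,\theta)|\le\rho\big\},
\]
where $|\cdot|$ is the Euclidean norm. Outside $\cN$ the weight of every packet
satisfies $\cR^2\gc\la\rho/T$. If $1/2\le|\xi|\le2$, this holds because
$\la|\bx-\bx(\theta)|^2\lc|Z|^2$. For other $\xi$ it follows from \eqref{energy}.
Thus \eqref{weighted} implies \eqref{main3}.

To prove \eqref{main2}, recall that $P$ and $S$ have bounded derivatives. For
$|\xi|\le2$, the map $\theta\mapsto\bx(\theta)$ is therefore bounded and Lipschitz,
and $\nabla_\theta\Psi$ is Lipschitz for bounded $\bx$, uniformly in $\mu$. Also
$1\lc|(P\xi,\mu)|\lc T$ on $\Theta_n$. Left multiplication by an element of
$\cB_\rho$ moves the points of $\cN$ by $O(\rho)$.

Choose a maximal $\rho^{1/2}$-separated subset of $\Theta_n$. By \eqref{crit} and
Taylor's formula, each $\bx\in\cB_\rho\cdot\cN$ satisfies
\begin{equation}\label{plate}
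|\bx-\bx(\theta')|\lc\rho^{1/2},\qquad|\Psi(\bx,\theta')|\lc T\rho
\end{equation}
for some $\theta'=(\xi',\mu')$ in this subset. By \eqref{aff}, this forces
$||\xi'|-1|\lc T\rho^{1/2}$, which leaves $O(T^{d_2+1}\rho^{-(d-1)/2})$ points
$\theta'$. Again by \eqref{aff}, each set \eqref{plate} has measure
$O(T\rho^{(d+1)/2})$. This proves \eqref{main2}, and with it Proposition
\ref{main}. \qed

\section{Hardy space estimates and interpolation}

Assume $\kappa<0$. Let the functions $\chi_j$, $j\ge1$, be supported in $[1/2,2]$
and bounded in $C^\infty$, and let
\[
\cA_j=2^{-j\frac{d-1}2}\chi_j(2^{-j}\sqrt L)e^{-i\sqrt L}.
\]
Put $\Delta_j=\widetilde\chi(2^{-j}\sqrt L)$, where
$\widetilde\chi\in C_c^\infty(0,\infty)$ equals $1$ on $[1/2,2]$. Then
$\cA_j=\Delta_j\cA_j=\cA_j\Delta_j$.

\begin{prop}\label{atom}
$\sum_j\|\cA_jf\|_1\lc\|f\|_{H^1}$.
\end{prop}

\begin{proof}
The $\cA_j$ are uniformly bounded on $L^1$, by Theorem \ref{L1}. So it suffices to
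consider an atom $f$ supported in $\cB_\rho$. Let $\la=2^j$. If $\la\rho\le1$, then
$\|\cA_jf\|_1\lc\|\Delta_jf\|_1\lc\la\rho$, by the cancellation of $f$ and
Hulanicki's theorem. Without using cancellation we shall prove that, for some
$\delta>0$,
\begin{equation}\label{high}
\|\cA_jf\|_1\lc(\la\rho)^{-\delta}\qquad\text{if }\la^{-1}\le\rho\le1 .
\end{equation}
This suffices for $\rho\le1$. If $\rho>1$, split $f$ into $O(\rho^Q)$ pieces supported
in left translates of $\cB_1$, and apply \eqref{high} with radius $1$ to each.

The operator $T_{\la,n}$ involves only central frequencies $|\mu|\lc2^n\la$. We have
$|f^\mu(x)|\lc\rho^{-d_1}$, and $f^\mu(x)=0$ for $|x|>\rho$. Hence \eqref{L2} and
Plancherel's theorem in $u$ give
\[
\|T_{\la,n}f\|_2\lc(2^n\la)^{d_2/2}\rho^{-d_1/2}.
\]
This bound, used in place of $\|f\|_2\lc\rho^{-Q/2}$, is what allows nonisotropic
atoms. By \eqref{main2} and the Cauchy--Schwarz inequality,
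\[
\la^{-\frac{d-1}2}\|T_{\la,n}f\|_{L^1(\cB_\rho\cdot\cN)}
\lc2^{n(d_2+1)}(\la\rho)^{-\frac{d_1-1}2}.
\]
Outside $\cB_\rho\cdot\cN$, the convolution $f*K_{\la,n}$ involves only values of
$K_{\la,n}$ outside $\cN$, so \eqref{main3} applies. Fix $\beta\in(\kappa,0)$. Since
$d_1\ge2$, these bounds and \eqref{main1} give
\[
\la^{-\frac{d-1}2}\|T_{\la,n}f\|_1\lc
\min\{2^{n\beta/2},\ 2^{n(d_2+1)}(\la\rho)^{-1/2}\}.
\]
Summing in $n$ and using \eqref{dec}, we obtain \eqref{high}.
\end{proof}

For $a\in S^{-\gamma}$ and $s\ge0$ we can write
$a(s)=a_0(s)+\sum_{j\ge1}2^{-j\gamma}\chi_j(2^{-j}s)$, with $a_0\in C_c^\infty(\R)$
and $\chi_j$ as above. The multiplier $a_0(\sqrt y)e^{-i\sqrt y}$ satisfies Mikhlin
conditions of all orders. It therefore defines a bounded operator on $H^1$ and on
$L^p$, $1<p<\infty$ \cite[Theorem 6.25]{FS}, and only the sum over $j$ remains.

\begin{proof}[Proof of Theorem \ref{H1}]
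The kernel of $\widetilde\chi(\sqrt L)$ is a Schwartz function with integral zero, so
it lies in $H^1$. Hence $\|\Delta_jh\|_{H^1}\lc\|h\|_1$, uniformly in $j$. Apply this
to $h=\cA_jf$ and use Proposition \ref{atom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lp}]
By duality we may assume $1<p<2$. We use the Marcinkiewicz theorem for Hardy spaces:
a linear operator which is bounded from $H^1(G)$ to $L^1(X)$ and from $L^2(G)$ to
$L^2(X)$, for some measure space $X$, is bounded from $L^p(G)$ to $L^p(X)$ (see
\cite[Theorem D]{CW} and \cite[Ch.~3]{FS}). Take $X=\mathbb N\times G$, with the
measure $2^{-j(d-1)}d\bx$ on the $j$th copy of $G$. The operator
$f\mapsto(2^{j(d-1)}\cA_jf)_j$ satisfies the hypotheses, by Proposition \ref{atom}
and the spectral theorem. The conclusion is
\[
\Big(\sum_j\big\|2^{-j\gamma(p)}\chi_j(2^{-j}\sqrt L)e^{-i\sqrt L}f\big\|_p^p\Big)^{1/p}
\lc\|f\|_p .
\]
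The inequality $\|\sum\Delta_jh_j\|_p\lc(\sum\|h_j\|_p^p)^{1/p}$ holds for $p=1$ and
$p=2$, hence for $1<p<2$. This proves the operator bound. Finally,
$(1+s^2)^{-\gamma/2}\cos s$ and $(1+s^2)^{(1-\gamma)/2}s^{-1}\sin s$ have the form
$\sum_\pm a_\pm(s)e^{\pm is}$ with $a_\pm\in S^{-\gamma}$, which gives \eqref{Sob}.
\end{proof}

\section{Lower bounds: proof of Theorem \ref{lower}}

Let $G=G_{r,k}$, $q=\binom k2$ and $\tau_0=2/(r+2)$. Choose a real $\chi$ with
$\chi(1)=1$, supported where $s>0$ and $|s^2-1|\le\tau_0/2$. Let $K_t$ be the kernel
of $\chi(\sqrt L)e^{-it\sqrt L}$. It is the image of a fixed Schwartz function, the
kernel of $\widetilde\chi(\sqrt L)$, under this operator. By dilation invariance it
thus suffices to show that, for large $t$,
\begin{equation}\label{goal}
\|K_t\|_p\gc t^{(d+r(k-1))(\frac1p-\frac12)-q(1-\frac1p)} .
\end{equation}
If $k=1$, the variables $c$ and $v$ below are absent.

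\subsection{\it The kernel near the matrices of rank $r$}
Write $x=(x',x'')\in\R^r\times\R^k$, and let $E_\alpha x=x'-\alpha x''$ for
$\alpha\in\R^{r\times k}$. With $h=1/t$ we introduce coordinates $(\tau,\alpha,c)$,
$c\in\mathfrak{so}(k)$, by
\begin{equation}\label{coord}
A=-\tau J_\circ\alpha,\qquad C=\tau\alpha^\intercal J_\circ\alpha+hc .
\end{equation}
Then
\[
J_\mu=\tau E_\alpha^\intercal J_\circ E_\alpha+h\diag(0,c),\qquad
d\mu=\tau^{rk}t^{-q}\,d\tau\,d\alpha\,dc .
\]
Put $x=tz$ and $z_0=(0,\tau_0^{1/2}e_1)$. We let $\bp=(\tau,\alpha,c,z,h)$ vary in a
small neighborhood of $\bp_0=(\tau_0,0,0,z_0,0)$.

The matrix $J_\mu$ has $r$ eigenvalues near $\pm i\tau_0$ and $k$ eigenvalues near
$0$. Let $\Pi$ be the real orthogonal projection belonging to the latter. It depends
smoothly on $\bp$. For $h=0$ its range is $\ker E_\alpha$ and $J_\mu\Pi=0$. Hence
$M=h^{-1}J_\mu\Pi$ is smooth, also at $h=0$. So is
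$\cE=\frac12\tr(|J_\mu|(I-\Pi))$. For $\alpha=0$ we have
\begin{equation}\label{alpha0}
\Pi=\diag(0,I),\qquad M=\diag(0,c),\qquad\cE=r\tau/2 .
\end{equation}

We split $L_{J_\mu}=L'+L''$, where $L'$ acts in $\ker\Pi$ and $L''\ge0$ acts in the
range of $\Pi$. By \S\ref{Mehlersec}, the lowest eigenvalue of $L'$ is $\cE$, which
is close to $1-\tau_0$. The next one is close to $1+\tau_0$. By the choice of $\chi$
only the lowest contributes, and
\[
K_t^\mu(x)=\mathcal G_\mu((I-\Pi)x)\;
\big[\chi(\sqrt{\cE+L''})\,e^{-it\sqrt{\cE+L''}}\delta\big](\Pi x).
\]
Here $\mathcal G_\mu$ is a positive Gaussian which is $\approx1$ on bounded sets.

Apply Lemma \ref{sub} with $\la=t$ to the second factor. The term
$e_t(\cE+L'')\delta$ is $O(t^{-N})$ pointwise, because by the heat kernel bound
$(1+L'')^{-k}$ maps $L^1$ to $L^2$ and $L^2$ to $L^\infty$, uniformly. By
\eqref{Mehler} with $\sigma=s/t$, the main term is $t^{(1-k)/2}$ times an integral
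over $s\in[1/4,4]$. Its amplitude is $a_t(s)$ times a smooth nonvanishing function
of $(s,\bp)$, and its phase is $t\varphi$, where
\[
\varphi(s,\bp)=-\frac s2-\frac{\cE}{2s}+\frac s2\inn{(B\cot B)\Pi z}{\Pi z},
\qquad B=\frac{iM}{2s}.
\]
We have $\varphi(s,\bp_0)=-\frac12(1-\tau_0)(s+1/s)$. So for $\bp$ near $\bp_0$
there is exactly one critical point in $s$, and it is nondegenerate and close to $1$.
Let $\Theta(\bp)$ be the critical value. Stationary phase gives
\begin{equation}\label{asym}
K_t^\mu(tz)=t^{-k/2}\,\mathcal G_\mu(t(I-\Pi)z)\,
\big(\mathfrak a(\bp)e^{it\Theta(\bp)}+O(t^{-1})\big),
\end{equation}
where $\mathfrak a$ is continuous and does not vanish.

\subsection{\it Choice of a base point}
We identify $\mathfrak{so}(k)$ with its dual by $v\cdot c=\sum_{i<j}v_{ij}c_{ij}$.

\begin{lemma}\label{base}
There are points $\bp_1=(\tau_1,0,c_1,z_0,0)$ arbitrarily close to $\bp_0$ with the
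following two properties.

(a) The Hessian of $\Theta$ in $(\tau,c)$ is invertible at $\bp_1$.

(b) The skew-symmetric matrix $v_1=-\nabla_c\Theta(\bp_1)$ is invertible if $k$ is
even. Its compression to $e_1^\perp$ is invertible if $k$ is odd.
\end{lemma}

\begin{proof}
Let $\alpha=0$, $z=z_0$ and $h=0$. By \eqref{alpha0}, $\varphi_\tau=-r/(4s)$ depends
only on $s$. Hence the Hessian in (a) has determinant
$-\varphi_{s\tau}^2\det(\varphi_{cc})/\varphi_{ss}$.

To study $\varphi_{cc}$ we use the operator concavity of $b\cot b$ (compare
\cite{Li}; this Hessian also underlies the lower bound in \cite{MM3}). Let $B$ and
$N$ be Hermitian $k\times k$ matrices with $\|B\|<\pi$, and let
$R_l=(I-B/(l\pi))^{-1}>0$. The partial fraction expansion
$B\cot B=I+\sum_{l\ge1}(2I-R_l-R_{-l})$ shows that
\[
\partial_N^2\inn{(B\cot B)e_1}{e_1}
=-2\sum_{l\ne0}(l\pi)^{-2}\,|R_l^{1/2}NR_le_1|^2 .
\]
Take $B=ic/(2s)$, with $c$ small and tridiagonal and all $c_{j,j+1}\ne0$. Then $e_1$
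is cyclic for $B$. The vectors $R_le_1$ span $\C^k$, since a rational function with
infinitely many zeros vanishes identically. So $\varphi_{cc}$ is negative definite,
and (a) holds at $(\tau_0,0,c,z_0,0)$.

Near this point $(\tau,c)\mapsto\nabla_{\tau,c}\Theta$ is an open map. The matrices
described in (b) are dense in $\mathfrak{so}(k)$, so a small perturbation gives both
properties.
\end{proof}

Let $Y=\R^{r\times k}$ if $k$ is even, and $Y=\{\alpha:\alpha z''=0\}$ if $k$ is odd.
The quadratic form
\[
\fq_v(\alpha)=v\cdot(\alpha^\intercal J_\circ\alpha)
\]
has the matrix $\frac12v\otimes J_\circ$. By (b), there is $\eps_1>0$ such that
$\fq_v$ is uniformly nondegenerate on $Y$ whenever $|v-v_1|\le\eps_1$ and
$|z-z_0|\le\eps_1$.

Next choose $\eps_2\ll\eps_1$ so that the following holds for
$|\bp-\bp_1|\le5\eps_2$. We have $|\nabla_c\Theta+v_1|\le\eps_1/2$ and
$|\mathfrak a(\bp)/\mathfrak a(\bp_1)-1|\le1/2$, and the Hessian in (a) is close to
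its value at $\bp_1$.

\subsection{\it A test function}
Let $\eta\ge0$ be a smooth function supported in the ball of radius $\eps_2$ about
$(\tau_1,0,c_1)$ and equal to $1$ on the ball of half that radius. Let
$0\le\eta_1\in C_c^\infty(\R^r)$ equal $1$ near $0$. For $|z-z_0|\le\eps_3$, where
$\eps_3\ll\eps_2$, define
\[
F_z(\mu)=e^{it\Theta(\bp)}\,\eta(\tau,\alpha,c)\,\eta_1(tE_\alpha z),\qquad
\check F_z(u)=\int e^{i\mu\cdot u}F_z(\mu)\,d\mu .
\]
The affine map $\alpha\mapsto E_\alpha z$ is onto $\R^r$ and has a zero of size
$O(\eps_3)$. Hence $\|F_z\|_1\approx\|F_z\|_2^2\approx t^{-r-q}$. On the support of
$F_z$ we have $|(I-\Pi)z|\lc|E_\alpha z|+h\lc1/t$, so the Gaussian in \eqref{asym} is
$\approx1$. It follows that
\begin{equation}\label{pair}
\Big|\int K_t^\mu(tz)\overline{F_z(\mu)}\,d\mu\Big|\gc t^{-k/2-r-q}.
\end{equation}

\begin{lemma}\label{disp}
$\|\check F_z\|_\infty\lc t^{-q-rk-(1+q)/2}$.
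\end{lemma}

\begin{proof}
Write the component of $u$ which is dual to $C$ as $t^2v$. By \eqref{coord}, there is
an affine function $\ell_u$ such that
\[
\check F_z(u)=t^{-q}\iiint
e^{i\tau(\ell_u(\alpha)+t^2\fq_v(\alpha))+it(v\cdot c+\Theta)}\,
\tau^{rk}\eta\;\eta_1(tE_\alpha z)\,d\alpha\,d\tau\,dc .
\]
If $|v-v_1|\ge\eps_1$, integration by parts in $c$ gives $O(t^{-N})$. So assume
$|v-v_1|<\eps_1$.

We show that the integral in which $\alpha$ is restricted to a translate of $Y$ is
$O(t^{-\dim Y-(1+q)/2})$. For even $k$ this is the assertion. For odd $k$ we have
$\dim Y=rk-r$, and $\eta_1$ confines the component of $\alpha$ in $Y^\perp$ to a set
of measure $O(t^{-r})$, so the assertion follows as well.

On the translate, $\ell_u+t^2\fq_v$ has a unique critical point $\alpha_*$, and it
equals a constant plus $t^2\fq_v(\alpha-\alpha_*)$. If $|\alpha_*|\ge2\eps_2$, the
gradient of the full phase along $Y$ is $\gc t^2$. Its higher derivatives are
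$O(t^2)$, and each derivative of the amplitude costs a factor $t$. Integration by
parts again gives $O(t^{-N})$.

If $|\alpha_*|<2\eps_2$, substitute $\alpha=\alpha_*+y/t$, $y\in Y$. Let
$\Theta_*(\tau,c)$ be the value of $\Theta$ at $\alpha=\alpha_*$. The integral becomes
\[
t^{-\dim Y}\iint e^{it\Theta_*(\tau,c)+i\ell(\tau,c)}I(\tau,c)\,d\tau\,dc,\qquad
I=\int_Ye^{i\tau\fq_v(y)}\,\Gamma\,dy ,
\]
where $\ell$ is linear and
\[
\Gamma=e^{it(\Theta-\Theta_*)}\tau^{rk}\eta(\tau,\alpha_*+y/t,c)\,
\eta_1(tE_{\alpha_*}z-yz'').
\]
The derivatives of $t(\Theta-\Theta_*)$ in $(\tau,c)$ are $O(|y|)$, and all its
derivatives which involve $y$ are bounded. Hence a derivative of $\Gamma$ of order
$j$ in $(\tau,c)$ and of any order in $y$ is $O((1+|y|)^j)$. The gradient of $\fq_v$
along $Y$ is $\gc|y|$, so each integration by parts in the region $|y|\ge1$ gains a
factor $|y|^{-1}$. Thus all derivatives of $I$ are bounded, uniformly in $t,u,z$.

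On the ball which supports $I$, the Hessian of $\Theta_*$ is close to a fixed
invertible matrix. The standard estimate for nondegenerate phases
\cite[Ch.~VIII]{St} bounds the integral in the $1+q$ variables $(\tau,c)$ by
$Ct^{-(1+q)/2}$, uniformly in $\ell$.
\end{proof}

\subsection{\it Conclusion}
Let $\vartheta=2/p-1$. Then
$\|\check F_z\|_{p'}\lc\|\check F_z\|_\infty^\vartheta\|F_z\|_2^{1-\vartheta}$. By
\eqref{pair}, Parseval's identity and H\"older's inequality,
\[
\|K_t(tz,\cdot)\|_{L^p(du)}\gc
t^{-\frac k2-r-q+\vartheta(q+rk+\frac{1+q}2)+(1-\vartheta)\frac{r+q}2}.
\]
This holds for $x=tz$ in a set of measure $\approx t^{r+k}$, which contributes a
further factor $t^{(r+k)/p}$ to $\|K_t\|_p$. The total exponent is affine in $1/p$.
It equals $-q/2$ for $p=2$, and
\[
\tfrac12(k+2rk+1+q)=\tfrac12(d+r(k-1))
\]
for $p=1$. This proves \eqref{goal}. \qed

If \eqref{Sob} holds, then the operators in Theorem \ref{lower} have norm
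$O(\la^\gamma)$ on $L^p$. So the case $(r,k)=(2,1)$ and duality give part (ii) of the
theorem in the introduction.

\section{Proof of Theorem \ref{mult}}

The multiplier $\chi(\sqrt y)e^{-it\sqrt y}$ has $L^2_\alpha$ norm $O(t^\alpha)$.
Part (ii) therefore follows from Theorem \ref{lower} by letting $p\to1$.

For the upper bounds we use a standard consequence of Calder\'on--Zygmund theory
\cite[Theorem 4.6]{Ma1}. If
\begin{equation}\label{cpt}
\|m(\sqrt L)\|_{1\to1}\lc\|m\|_{L^2_\alpha}
\end{equation}
for all $\alpha>\alpha_0$ and all $m$ supported in $[3/4,3/2]$, then
$\varsigma(L)\le\alpha_0$. Take $\chi=1$ on that interval and write
$m(s)=\chi(s)\int b(t)e^{-its}dt$, so that
$\|(1+|t|)^\alpha b\|_2\approx\|m\|_{L^2_\alpha}$. Theorem \ref{L1} and the
Cauchy--Schwarz inequality give \eqref{cpt} for
$\alpha>\frac12(d+\max\{\kappa,0\})$. With the lower bound of \cite{MM3}, this
proves (i).

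Now let $G=N_{d_1,2}$. We regard $u$ and $\mu=J_\mu$ as skew-symmetric matrices, with
$\mu\cdot u=\sum_{i<j}\mu_{ij}u_{ij}$. Let
\[
\Lambda=\max\{r(d_1-r-1):\ 0\le r\le d_1,\ r\text{ even}\}.
\]
We prove $\varsigma(L)\le(d+\Lambda)/2$ for every $d_1$. For $3\le d_1\le7$ we have
$\Lambda=2(d_1-3)$, so this and (ii) give (iii). Let
\[
m_\la(s)=\chi(s)\int_\la^{2\la}b(t)e^{-its}dt,\qquad\|b\|_{L^2[\la,2\la]}=1 .
\]
By a dyadic decomposition in $t$ and by scaling, it suffices to show that
\begin{equation}\label{freegoal}
\|m_\la(\sqrt L/\la)\|_{1\to1}\lc\la^{(d+\Lambda)/2+C\eps}
\qquad\text{for all }\eps>0 .
\end{equation}

Let $w_1(\mu)\ge\dots\ge w_{d_1}(\mu)$ be the eigenvalues of $W_\mu$. Take a unit
lattice partition of unity on $\{|\mu|\le C\la\}$. Group its terms according to the
tuple $\bw$ obtained by rounding the $w_i$ at the lattice point down to powers of two.
This gives $O((\log2\la)^{d_1})$ functions $\psi_\bw$ with bounded derivatives. Let
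$K_\bw$ be the kernel of $\psi_\bw(U/\la)m_\la(\sqrt L/\la)$. For a large constant
$C_1$ put
\begin{align*}
\Omega_\bw&=\{\mu:\ C_1^{-1}\bw_i\le w_i(\mu)\le C_1\bw_i\text{ for all }i\},\\
\Sigma_\bw&=\bigcup_{\mu\in\Omega_\bw}
\{(x,u):\ |W_\mu x|+\|W_\mu u\|\le C_1\la^{2\eps}\}.
\end{align*}

\subsection*{\it The $L^2$ norm}
We have $\int_1^2|m_\la(s\sqrt y/\la)|^2ds\lc e^{-2y/\la^2}$ and
$\|e^{-L_J/\la^2}\delta\|_2^2\lc\la^{d_1}$. Use Plancherel's theorem in $u$ and average
over the dilations by $s\in[1,2]$, which keep $\supp\psi_\bw$ inside $\Omega_\bw$.
This gives
\begin{equation}\label{freeL2}
\|K_\bw\|_2^2\lc\la^d|\Omega_\bw| .
\end{equation}

\subsection*{\it Localization}
We claim that $\|K_\bw\|_{L^1(G\setminus\Sigma_\bw)}=O(\la^{-N})$. After a dilation by
$t/\la\in[1,2]$, it suffices to consider the operator
\[
\psi_\bw(\la U/t^2)\chi(\sqrt L/t)e^{-i\sqrt L}.
\]
We decompose it as in \eqref{dec} and \S\ref{L1sec}, with $t$ in place of $\la$. The
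only change in \eqref{Kxi} is the extra factor $\psi_\bw(\la s\mu/t)$. Its
$\mu$-derivatives are bounded, and each $s$-derivative costs $O(\la)$. So Lemma
\ref{packet} holds with $1+|Z|+|\Psi|$ in place of $\cR$. By \eqref{ell}, this weight
is $\gc1+|\xi|$. Up to an $L^1$ error $O(\la^{-N})$ we may therefore assume that
$|\xi|+|y|+|v|\le\la^\eps$. The packets which occur have centers $\mu$ with
$w_i(\mu)\approx\bw_i\lc\la$. In particular
$|W_\mu x|\lc|\xi|+|y|\lc\la^\eps$.

Let $e_i$ be real orthonormal eigenvectors of $W_\mu$, and let
$\nu=e_ie_j^\intercal-e_je_i^\intercal$ with $i<j$. The matrix $B_\nu$ links only the
eigenspaces for $w_i$ and $w_j$. Hence $H_\mu(\nu)\approx1/w_i$. For the same reason,
\eqref{DK} and \eqref{dd} give
$\|\partial_\nu S\|+\|W^{-1}\partial_\nu P\|\lc1/w_i$. By \eqref{utheta} and the
definition of $v$,
\[
|\nu\cdot u|\lc|\xi|^2w_i^{-1}+(1+|\xi|)\,|v|\,(\la w_i)^{-1/2}
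\lc\la^{2\eps}w_i^{-1}.
\]
Thus $\|W_\mu u\|\lc\la^{2\eps}$, and the claim follows.

\subsection*{\it The volumes}
Let $\mathbf W=\diag(\bw)$ and $M=\prod_{i<j}\bw_i/\bw_j$. For small $c>0$, the set
\[
\mathcal O=\{e^X:\ X\in\mathfrak{so}(d_1),\ |X_{ij}|\le c\,\bw_j/\bw_i\text{ for }i<j\}
\]
is symmetric and has Haar measure $\approx M^{-1}$, and
$\|\mathbf WO\mathbf W^{-1}\|\lc1$ for $O\in\mathcal O$. A maximal disjoint family of
translates $O_l\mathcal O$ has $O(M)$ members, and the sets $O_l\mathcal O^2$ cover the
orthogonal group. Put $\mathbf W_l=O_l\mathbf WO_l^{-1}$. For each $\mu\in\Omega_\bw$
there is then an $l$ with
$\|\mathbf W_lW_\mu^{-1}\|+\|\mathbf W_l^{-1}W_\mu\|\lc1$.

It follows that $\Omega_\bw$ is covered by the sets
$\{\|\mathbf W_l^{-1}\mu\|\lc1\}$, and $\Sigma_\bw$ by the sets
$\{|\mathbf W_lx|+\|\mathbf W_lu\|\lc\la^{2\eps}\}$. Since $\mu$ and $u$ are
skew-symmetric,
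\[
|\Omega_\bw|\lc M\prod_{i<j}\bw_j,\qquad
|\Sigma_\bw|\lc\la^{C\eps}M\prod_i\bw_i^{-1}\prod_{i<j}\bw_i^{-1}.
\]
With \eqref{freeL2} and the Cauchy--Schwarz inequality we obtain
\[
\|K_\bw\|_{L^1(\Sigma_\bw)}^2\lc\la^{d+C\eps}\prod_i\bw_i^{\,d_1-2i}.
\]
Here $C\la\ge\bw_1=\bw_2\ge\bw_3=\bw_4\ge\dots\ge1$, and $\bw_{d_1}=1$ if $d_1$ is
odd. These conditions place $(\log\bw_i)_i$ in a simplex, so the product is largest
at a vertex. At a vertex the first $r$ entries of $\bw$ equal $C\la$, with $r$ even,
and the others equal $1$. The product there is $(C\la)^{r(d_1-r-1)}\lc\la^\Lambda$.
Summing over $\bw$ gives \eqref{freegoal}. \qed

\end{document}
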